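\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\title[Collapsing along stable degenerations]{Collapsing of negative K\"ahler-Einstein metrics along stable degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the collapsing of K\"ahler-Einstein metrics along an arbitrary stable degeneration of canonically polarized manifolds. Near a general point of each log canonical center, we find the exact growth rate of the potentials and the dimension of the collapsed limits. At a maximally degenerate point, the pointed Gromov-Hausdorff limit exists without passing to a subsequence. On an open dense subset of full measure it is an affine K\"ahler manifold solving a real Monge-Amp\`ere equation, and the collapsing is smooth there. This extends a theorem of Y.~Zhang on $\mathbb{Q}$-factorial toroidal degenerations.
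\end{abstract}
\maketitle

\section{Introduction}

A projective $n$-manifold with ample canonical bundle carries exactly one K\"ahler metric $\omega$ with ${\rm Ric}(\omega)=-\omega$ \cite{Au,Yau}. This paper concerns the regions where these metrics collapse when the complex structure degenerates.

After a finite base change, every algebraic one-parameter family of such manifolds can be completed to a \emph{stable degeneration} $\pi:\X\to\Delta$ (cf.\ \cite{Ko2}). This means that $\X$ is normal, $X_t=\pi^{-1}(t)$ is smooth for $t\neq0$, $\K=\K_{\X/\Delta}$ is $\mathbb{Q}$-Cartier and relatively ample, and $(\X,X_0)$ is log canonical (lc). Let $\omega_t$ be the K\"ahler-Einstein metric of $X_t$. Its non-collapsed limits were found by Tian, Leung--Lu and Ruan for normal crossing and toroidal degenerations \cite{Ti,LL,Ru}, and by Song and Song--Sturm--Wang in general \cite{So,SSW}. See also \cite{PS} for the limit of the volume forms.

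The collapsed limits were studied by Zhang \cite{Zh}, assuming that $\pi$ is toroidal and $\X$ is $\mathbb{Q}$-factorial. He attached to each stratum of $X_0$ a subsequential limit, showed that it is a complete Riemannian manifold, and computed its dimension. For a point stratum he identified the limit with the Cheng--Yau metric of a simplex. His proof rests on explicit approximate metrics of bounded curvature. Outside the toroidal case the curvature can blow up, as it does in the family of sextic surfaces that Fu, Hein and Jiang \cite{FHJ} describe by gluing.

The corresponding problem for Calabi-Yau manifolds is the metric SYZ conjecture. Its version on a region of almost full volume was recently proved by Li \cite{Li4}, using the valuatively independent bases of Blum and Liu \cite{BL}. The Gromov-Hausdorff limit is the subject of the stronger conjecture of Kontsevich and Soibelman \cite{KS}.

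An \emph{lc place} of $(\X,X_0)$ is a quasi-monomial valuation of log discrepancy zero, and its center $Z\subset X_0$ is an \emph{lc center}. Let $d(Z)+1$ be the largest rational rank of an lc place with center $Z$. For a toroidal degeneration, the lc centers are the strata and $d(Z)$ is the dimension of the dual cell. The following theorem is contained in Theorems \ref{main} and \ref{main2}.

\begin{theorem}\label{intro}
Let $\pi:\X\to\Delta$ be a stable degeneration and $Z$ an lc center. There are points $p_t\in X_t$ approaching $Z$ such that every pointed measured Gromov-Hausdorff limit of $(X_t,\omega_t,p_t)$, as $t\to0$, has rectifiable dimension $d(Z)+2\dim_\C Z$.

If $d(Z)=n$, then for suitable $p_t$ the whole family converges as $t\to0$. The limit has an open dense subset of full measure, over which the collapsing is smooth, and on which in affine coordinates
$$g=\frac12\sum_{i,j=1}^n\frac{\partial^2\phi}{\partial x_i\partial x_j}dx_idx_j,\qquad \det\Big(\frac{\partial^2\phi}{\partial x_i\partial x_j}\Big)=\kappa e^{\phi}.$$
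\end{theorem}

We also show that near a general point of $Z$ the infimum of the K\"ahler-Einstein potential is
$$-(n+d(Z)-\dim Z)\log|\log|t||+O(1).$$
Pointwise lower bounds of double logarithmic type, with an $\epsilon$-loss in the coefficient, are due to Di Nezza, Guedj and Guenancia \cite{DGG}, and were refined on the central fiber by Tang \cite{Ta}. For toroidal points, Corollary \ref{coro} removes the $\mathbb{Q}$-factoriality from Zhang's identification of the limit, as he expected to be possible.

Two questions remain open. When $d(Z)=n$, we do not prove that the limit is homeomorphic to the space of lc places over $Z$, or that its singular set has codimension two, as the analogue of \cite{KS} would predict. When $0<d(Z)<n$, we determine the dimension of the limits but not their uniqueness or regularity.

The proofs use no curvature bound beyond the Einstein equation. From Li's work on Calabi-Yau degenerations we borrow the use of Skoda estimates at the scale $|\log|t||$, of Savin's theorem, and of approximation by sections \cite{Li1,Li2,Li3}. Valuative independence is not needed. Instead we build peak sections at the points where the limit potential is twice differentiable. To prove that the metric limit is unique, we recover its Laplacian by perturbing the Monge-Amp\`ere equation.

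Section 2 fixes the setting and states the main theorems. Section 3 proves the potential estimate and the dimension formula. Section 4 treats the maximally degenerate points.

\section{Main Theorems}

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $L=-\log|t|$ and $\Box=\tr_{\omega_t}dd^c$. All statements are for small $t\neq0$. The letters $C,c$ denote positive constants independent of $t$. Unless otherwise specified, $m$ is a sufficiently divisible positive integer.

\subsection{Semi-flat K\"ahler-Einstein metric}
On $(\C^*)^n$ put
$$w_j=-L^{-1}\log z_j=x_j+\sqrt{-1}\vartheta_j,\qquad f_t(z)=(x_1,\dots,x_n).$$
Let $\phi$ be a smooth convex solution of
\begin{equation}\label{rma}
\det D^2\phi=\kappa e^{\phi},\qquad\kappa>0,
\end{equation}
on an open set $R\subset\R^n$. Then $\omega_t^{sf}=dd^c(\phi\circ f_t)$ is a K\"ahler-Einstein metric on $f_t^{-1}(R)$. The fibers of $f_t$ are flat tori of diameter $O(L^{-1})$, and $\omega^{sf}_t$ collapses to $g_\phi=\frac12\sum\phi_{ij}dx_idx_j$. On a bounded convex domain, \eqref{rma} has a solution which tends to $+\infty$ at the boundary and for which $g_\phi$ is complete \cite[Theorem 4.4]{CY}. We call $g_\phi$ the Cheng--Yau metric. Our $\phi$ is twice the potential used in \cite{Zh}.

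\subsection{Stable degeneration}
Let $\pi:\X\to\Delta$ be a stable degeneration. We always assume that it is the restriction of a projective family over an algebraic curve with local parameter $t$. Sections $\sigma_j$ of $r\K$ which embed $\X$ over $\Delta$ give volume forms $V_t=(\sum|\sigma_j|^2)^{1/r}$, norms $\|\cdot\|$ on the multiples of $\K$, and the K\"ahler form $\theta=dd^c\log V_t$. The potential $\varphi_t$ is defined by
$$\omega_t=\theta+dd^c\varphi_t,\qquad\omega_t^n=e^{\varphi_t}V_t.$$

The pair $(\X,(1-\epsilon)X_0)$ is klt, so \cite[Corollaries 1.3.2 and 1.4.3]{BCHM} give the following.
\begin{itemize}
\item[(a)] Any finite set of exceptional divisorial lc places is the set of exceptional divisors of a $\mathbb{Q}$-factorial projective birational model of $\X$. On this model every divisor has a finitely generated section ring over $\X$.
\end{itemize}
For each lc center $p$ which is a point, extract one lc place $E$ over $p$ and pass to the ample model of $-E$. The fiber over $p$ then supports a $\mathbb{Q}$-Cartier divisor. We now make a finite base change, which does not affect the metrics. Semistable reduction and the minimal model program over this model give $\Pi:\Y\to\X$, an isomorphism over $\Delta^*$, with the following properties. The variety $\Y$ is $\mathbb{Q}$-factorial, $Y_0=\sum E_i$ is reduced, $(\Y,Y_0)$ is dlt, $\K_{\Y/\Delta}=\Pi^*\K$, and each of the fibers $\Pi^{-1}(p)$ is a union of components $E_i$.

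A \emph{stratum} is an irreducible component $S$ of some $\bigcap_{i\in I}E_i$. We use the following facts \cite[Theorems 4.16 and 4.40]{Ko1}.
\begin{itemize}
\item[(b)] $S$ is normal of codimension $\sharp I$ and is a connected component of the intersection. At its generic point $(\Y,Y_0)$ is simple normal crossing (snc). The lc places with $v(t)=1$ are the monomial valuations $v_x$ along the strata, where $x$ lies in the open simplex $B_S=\{x\in\R^I_{>0}\,|\,\sum x_i=1\}$.
\item[(c)] Let $Z$ be an lc center. The strata which are minimal among those whose image contains $Z$ have image $Z$ and dimension $n-d(Z)$. Any two are joined by a chain of strata of dimension $n-d(Z)+1$ with image $Z$.
\end{itemize}
In particular $d(Z')\leq d(Z)$ if $Z'\supset Z$.

Let $(W,\nu)$ be a pointed measured Gromov-Hausdorff limit of manifolds of fixed dimension with Ricci curvature bounded below. By \cite{CC,CN} there is an integer $\ell$ such that $\nu$-almost all of $W$ is covered by countably many sets which are bi-Lipschitz to subsets of $\R^\ell$ and on which $\nu\ll\mathcal{H}^\ell$. This $\ell$ is the \emph{rectifiable dimension} of $W$.

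\begin{theorem}\label{main}
Let $Z$ be an lc center, $k=\dim Z$ and $d=d(Z)$. Let $U\subset\X$ be a sufficiently small neighborhood of a general point of $Z$.
\begin{itemize}
\item[i)] $\inf_{U\cap X_t}\varphi_t=-(n+d-k)\log L+O(1)$.
\item[ii)] There are points $p_t\in U\cap X_t$, accumulating only on $Z$, such that every pointed measured Gromov-Hausdorff limit of $(X_t,\omega_t,p_t)$, as $t\to0$, has rectifiable dimension $d+2k$.
\end{itemize}
\end{theorem}

\subsection{Maximally degenerate points}
Let $\mathcal{P}$ be the finite set of lc centers with $d=n$. They are the images of the point strata $o$. Near $o$ choose algebraic coordinates with $t=z_0\cdots z_n$. Then $z_1,\dots,z_n$ define a torus fibration $f_t$ of a part of $X_t$ over any given compact subset of $B_o$. Put
$$B=\bigsqcup_oB_o,\qquad B_p=\bigsqcup_{\Pi(o)=p}B_o\quad(p\in\mathcal{P}).$$

\begin{theorem}\label{main2}
Assume $\mathcal{P}\neq\emptyset$. There are a function $\phi$ on $B$, convex on each simplex, and an open set $R\subset B$ of full Lebesgue measure, such that the following hold as $t\to0$, without passing to a subsequence.
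\begin{itemize}
\item[i)] On $R$, $\phi$ is a smooth solution of \eqref{rma}, with $\kappa$ constant on each simplex. For every compact $K\subset R$ and every $l$,
$$\|\omega_t-\omega^{sf}_t\|_{C^l(f_t^{-1}(K),\,\omega_t^{sf})}\to0.$$
\item[ii)] If $\mathfrak{m}_p$ is the maximal ideal of $p\in\mathcal{P}$, then on $B_p$
$$c\,|\log v_x(\mathfrak{m}_p)|-C\leq\phi(x)\leq C|\log v_x(\mathfrak{m}_p)|+C.$$
\item[iii)] Let $x\in R_p=R\cap B_p$ and $p_t\in f_t^{-1}(x)$. Then $(X_t,\omega_t,L^n\omega_t^n,p_t)$ converges in the pointed measured Gromov-Hausdorff sense to a space $W$. There is a locally isometric open embedding $(R_p,g_\phi)\to W$ whose image is dense and has full measure.
\end{itemize}
\end{theorem}

\begin{corollary}\label{coro}
Suppose that $(\X,p)$ is analytically isomorphic to the germ of an affine toric variety at its fixed point, and that $t$ is a monomial defining the reduced toric boundary. Let $B_\sigma$ be the open polytope $\{v(t)=1\}$ in the corresponding cone $\sigma$, which need not be simplicial. Then $W$ is $B_\sigma$ with its Cheng--Yau metric, and the collapsing is smooth over all of $B_\sigma$.
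\end{corollary}

\begin{example}
For $n\geq2$ and $a\geq n+3$ let
$$X_t=\{z_0\cdots z_nw^{a-n-1}+z_0^a+\dots+z_n^a=tw^a\}\subset\PP^{n+1}.$$
The only singular point of $X_0$ is $p=\{z=0\}$, so the family is not toroidal. Scaling $z$ degenerates the local equation to $z_0\cdots z_n$, hence $(\X,X_0)$ is lc. The monomial valuations with nearly equal weights are lc places. Thus $d(p)=n$, and Theorem \ref{main2} applies.
\end{example}

\section{Proof of Theorem \ref{main}}

Put
$$\psi_t=\varphi_t+(n+d-k)\log L,\qquad\nu_t=L^{n-k}\omega_t^n=e^{\psi_t}L^{-d}V_t.$$

\subsection{Subsolutions}
An lc center $Z'$ with $\dim Z'<k$ or $d(Z')>d$ does not contain $Z$. Choose a section $\tau$ of $m\K$ which vanishes on all such $Z'$ but not on $Z$. If there is no such $Z'$, take $\tau=1$. General sections $\alpha_0,\dots,\alpha_k$ and $\beta_0,\dots,\beta_{n-k}$ of $m\K$ define a rational map
$$\Gamma=(\Gamma_1,\Gamma_2):\X\dashrightarrow M=\PP^k\times\PP^{n-k}.$$
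It is generically finite on the fibers, and $\Gamma_1$ is dominant on every lc center of dimension at least $k$. Set $\varepsilon=1/(3m)$ and
$$\mu_t=L^{-d}\|\tau\|^{2\varepsilon}V_t.$$
We write $|A|$ for the Fubini-Study volume of a Borel set $A$.

\begin{lemma}\label{mass}
We have $\mu_t(X_t)\leq C$. There are $\gamma,N>0$ such that, for $A_1\subset\PP^k$ and $A\subset M$,
$$\mu_t(\Gamma_1^{-1}A_1)\leq C|A_1|^\gamma,\qquad\mu_t(\Gamma^{-1}A)\leq C|t|^{-N}|A|^\gamma.$$
\end{lemma}

\begin{proof}
Take a log resolution of $(\X,X_0+{\rm div}\,\tau)$ on which $\Gamma$ is a morphism, and cover its central fiber by finitely many small polydiscs. In each of them $t=z^b$, and $\mu_t$ is comparable to $L^{-d}\prod|z_i|^{2a_i}$ times the Haar measure of $\{z^b=t\}$ (cf.\ \cite{BJ}). Here $a_i\geq0$, with equality only if $\{z_i=0\}$ is an lc place on which $\tau$ does not vanish.

Let $I_0=\{i\,|\,a_i=0\}$ and $T=\{z_i=0,\ i\in I_0\}$. If $I_0\neq\emptyset$, then $T$ dominates an lc center $Z'$ with $\tau|_{Z'}\not\equiv0$. Hence $\sharp I_0\leq d+1$ and $\Gamma_1|_T$ is dominant. In the variables $y_i=-\log|z_i|$, the mass of the polydisc is at most
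$$CL^{-d}\int_{\{y\geq0,\ b\cdot y=L\}}e^{-2a\cdot y}\leq C.$$

Let $J\not\equiv0$ be holomorphic near the closed polydisc. Repeating this computation on a log resolution of $Jz_0\cdots z_n$ gives, for small $\gamma>0$,
\begin{equation}\label{J}
\int|J|^{-\gamma}d\mu_t\leq C\ \text{ if }J|_T\not\equiv0,\qquad\int|J|^{-\gamma}d\mu_t\leq C|t|^{-N}\ \text{ in general}.
\end{equation}
Indeed, positive exponents stay positive for small $\gamma$. The divisors with exponent zero lie over $t=0$ and their centers contain $T$. In the first case $J$ does not vanish on them, and in the second a power of $t$ compensates for its vanishing.

Let $H$ be $\Gamma_1$ or $\Gamma$, with target of dimension $l$. Differentiate $H$ along a basis of the vector fields $\sum c_iz_i\partial_i$ with constant $c_i$ and $\sum c_ib_i=0$. Some $l\times l$ minor $J$ of the resulting matrix is not identically zero. For $H=\Gamma_1$ we can arrange $J|_T\not\equiv0$, because, when $I_0\neq\emptyset$, these fields span the tangent space of $T$ at a general point.

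In logarithmic coordinates on $X_t$, the derivatives of $H$ are bounded, and the density of $\mu_t$ varies by a bounded factor on balls of a fixed radius. For $0<\eta<1$, cover $\{|J|\geq\eta\}$ with bounded overlap by balls of radius $c\eta$ centered in this set. On each $l$-dimensional slice of such a ball in the directions of the minor, $H$ is injective and $|J|\geq\eta/2$. Fubini's theorem gives, in the polydisc,
$$\mu_t(H^{-1}A)\leq\eta^\gamma\int|J|^{-\gamma}d\mu_t+C\eta^{-2n-2}|A|.$$
Take $\eta=|A|^{1/(2n+3)}$, use \eqref{J}, and decrease $\gamma$.
\end{proof}

\begin{lemma}\label{sub}
Let $g\geq0$ satisfy $\|g\|_{L^2(\mu_t)}\leq1$. Put $a=2m$ and $b_t=\log\sum\|\alpha_i\|^2+L^{-1}\log\sum\|\beta_i\|^2$. There is an $a\theta$-psh function $u$ on $X_t$ such that, outside the poles of $b_t$,
$$|u-b_t|\leq C,\qquad(a\theta+dd^cu)^n\geq cL^{k-n}g\mu_t.$$
If $k=0$, we may instead take $a=m/L$ and $-C\leq u\leq0$. The constants do not depend on $g$.
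\end{lemma}

\begin{proof}
Let $\omega_L=\omega_{\PP^k}+L^{-1}\omega_{\PP^{n-k}}$ on $M$. Let $v$ be $\omega_L$-psh with $\sup v=0$, and let $\bar v$ be its mean over the second factor. Then $\bar v$ is $\omega_{\PP^k}$-psh and $v\leq\bar v+C/L$. The uniform Skoda inequality on each projective space gives
$$|\{\bar v<-s\}|\leq Ce^{-cs},\qquad|\{v<\bar v-s\}|\leq Ce^{-cLs}.$$
By Lemma \ref{mass},
$$\mu_t(v\circ\Gamma<-2s)\leq Ce^{-c\gamma s}+Ce^{(N-c\gamma s)L}.$$
Hence $\int e^{-2c'v\circ\Gamma}d\mu_t\leq C$ for some $c'>0$. Let $\nu$ be the sum of $\Gamma_*(g\mu_t)$ and the Fubini-Study measure. Its mass lies between two positive constants, and $\int e^{-c'v}d\nu\leq C$ by the Cauchy-Schwarz inequality.

We apply Ko\l odziej's estimate \cite{Kol1} in the form \cite[Theorem A]{DGG}. It says that if a probability measure satisfies such an exponential bound for all normalized $\omega$-psh functions, then it is the normalized Monge-Amp\`ere measure of an $\omega$-psh function whose oscillation is bounded in terms of $n$, $c'$ and $C$ only. Since $\int\omega_L^n\geq cL^{k-n}$, we get $v$ with
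$$-C\leq v\leq0,\qquad(\omega_L+dd^cv)^n\geq cL^{k-n}\nu.$$
Put $u=v\circ\Gamma+b_t$. Then $a\theta+dd^cu\geq\Gamma^*(\omega_L+dd^cv)$, and $\Gamma^*\nu\geq g\mu_t$ wherever $\Gamma$ is a local biholomorphism. If $k=0$, omit the term containing $\alpha_0$. The $n+1$ sections $\beta_i$ then have no common zero, so $u$ is bounded.
\end{proof}

Take $g$ constant and put $w=\varepsilon(u+\log\|\tau\|^2)-C_1$. This function is $\theta$-psh. For large $C_1$ it satisfies
$$(\theta+dd^cw)^n\geq cL^{k-n}\mu_t\geq e^wL^{k-n-d}V_t,$$
while $\omega_t^n=e^{\psi_t}L^{k-n-d}V_t$. The comparison principle on $\{\psi_t<w\}$ gives $\psi_t\geq w$. Therefore
\begin{equation}\label{lower}
\psi_t\geq-C\quad\text{on }U\cap X_t,
\end{equation}
provided that $\overline U$ avoids the zeros of $\tau$ and the two base loci. If $d=n$, then $k=0$ and $\tau=1$, and \eqref{lower} holds on all of $X_t$.

\subsection{Upper bound}
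Let $\eta$ be a local wedge product of $n$ one-forms on $\Y$. Assume that each factor is either the differential of a holomorphic function or $d\log s_i$, where $s_i$ is a local equation of $mE_i$. Then $\eta\wedge d\log t$ has at most simple poles along $Y_0$. By normality,
\begin{equation}\label{forms}
|\eta|^2\asymp|g_\eta|^{2/r}V_t\quad\text{on }X_t
\end{equation}
for a holomorphic function $g_\eta$. In particular $\theta^n\leq CV_t$, so $\varphi_t\leq C$ by the maximum principle.

Let $S\subset E_0\cap\dots\cap E_d$ be a minimal stratum over $Z$. For $U$ as in the theorem, $S$ meets no other $E_i$ over $\overline U$. Choose holomorphic functions $\zeta=(\zeta_1,\dots,\zeta_k)$ on $U$ which are coordinates on $Z$ centered at the given point, scaled so that $Z\cap\{|\zeta|\leq1\}$ is compact in $U$. Using smooth metrics on $\OO(mE_i)$, put
$$x_i=-\frac{\log\|s_i\|}{mL},\qquad x=(x_1,\dots,x_d).$$
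Fix a closed ball $\{|x-x^0|\leq r_0\}\subset B_S$. Let $\Omega_t$ be the part of $X_t$ near $S$ where $|x-x^0|<r_0$ and $|\zeta|<1$. It lies within distance $O(e^{-cL})$ of $S$. Hence
$$\varrho=(r_0^2-|x-x^0|^2)(1-|\zeta|^2)$$
vanishes on the whole boundary of $\Omega_t$.

Let $\omega_\Y$ be a K\"ahler form on $\Y$. Since $\pm dd^cx_i\leq CL^{-1}\omega_\Y$, for large $A$ the closed form
$$\tilde\omega=dd^c(|x|^2+|\zeta|^2)+AL^{-1}\omega_\Y$$
is comparable on $\Omega_t$ to $\sum\sqrt{-1}\partial x_i\wedge\bar\partial x_i+dd^c|\zeta|^2+L^{-1}\omega_\Y$. We claim that
\begin{equation}\label{ref}
\tilde\omega^n\leq CL^{k-n-d}V_t\quad\text{on }\Omega_t.
\end{equation}
Indeed, $\tilde\omega^n$ is bounded by a sum of terms $CL^{b-n-a}|\eta|^2$, where $\eta$ has $a\leq d$ factors $d\log s_i$ and $b\leq k$ factors $d\zeta_j$. If $a=d$, use \eqref{forms}. If $a<d$, then $\eta\wedge d\log t$ has zero residue at the generic point of $S$. So $g_\eta$ vanishes on $S$ and is $O(e^{-cL})$ on $\Omega_t$.

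Write $\theta=dd^ch$ on $U$, with $h$ bounded. At the maximum of $\psi_t+h+2n\log\varrho$ on $\Omega_t$ we have $\omega_t\leq C\varrho^{-2}\tilde\omega$. By \eqref{ref}, $e^{\psi_t}\varrho^{2n}\leq C$ at that point. Thus
\begin{equation}\label{upper}
\psi_t\leq C-2n\log\varrho\quad\text{on }\Omega_t.
\end{equation}
Together with \eqref{lower}, this proves i).

\subsection{Dimension of the limit}
Let $\Phi=(x,\zeta)$. A smooth cutoff function $\chi$ of $\Phi$ satisfies $\pm dd^c\chi\leq C\tilde\omega$. For a closed positive form $T$ we have $\int\chi\,\omega_t\wedge T=\int(\psi_t+h)\,dd^c\chi\wedge T$. Iterating this, and using \eqref{lower}, \eqref{ref}, \eqref{upper} and Lemma \ref{mass}, we get
\begin{equation}\label{cln}
L^{n-k}\int_{\{\varrho\geq\delta\}}\omega_t^j\wedge\tilde\omega^{n-j}\leq C_\delta,\qquad0\leq j\leq n,\ \delta>0.
\end{equation}
As in \cite{LT}, the case $j=1$ will bound distances from above. The case $j=n-1$ will bound them from below.

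Take an snc point of $S$ with $\zeta=0$ at which $S\to Z$ is a submersion, and coordinates $(z_0,\dots,z_d,\zeta,y)$ there with $t=z_0\cdots z_d$. Put $w_j=-L^{-1}\log z_j$ for $1\leq j\leq d$. Let $D_t\subset\Omega_t$ be given by
$$|{\rm Re}\,w-x^0|<c,\qquad0<{\rm Im}\,w_j<2\pi/L,\qquad|\zeta|<c,\qquad|y|<c.$$
In the coordinates $(w,\zeta,L^{-1/2}y)$, the set $D_t$ is convex and $\tilde\omega$ is uniformly equivalent to the Euclidean metric. Both $\nu_t$ and $L^{n-k}\tilde\omega^n$ are comparable on $D_t$ to its normalized Lebesgue measure.

In a length space with a doubling measure and a $(1,1)$-Poincar\'e inequality, the maximal operator $\mathsf{M}$ is of weak type $(1,1)$, and
\begin{equation}\label{haj}
\begin{split}
|f(a)-f_{B(a,r)}|&\leq Cr\,\mathsf{M}|\nabla f|(a),\\
|f(a)-f(b)|&\leq C\dist(a,b)\big(\mathsf{M}|\nabla f|(a)+\mathsf{M}|\nabla f|(b)\big),
\end{split}
\end{equation}
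where $f_{B(a,r)}$ is the mean (cf.\ \cite{HK}). This applies with uniform constants to convex Euclidean domains. Since ${\rm Ric}(\omega_t)=-\omega_t$, it also applies to $(X_t,\omega_t,\nu_t)$ at bounded scales.

Let $d_t$ be the distance of $\omega_t$. On $D_t$, the Euclidean gradient of $d_t(a,\cdot)$ is at most $C(\tr_{\tilde\omega}\omega_t)^{1/2}$, which is bounded in $L^2(\nu_t)$ by \eqref{cln}. So there is $A'_t\subset D_t$ with $\nu_t(A_t')\geq c$ on which
$$d_t(a,b)\leq C|\Phi(a)-\Phi(b)|+CL^{-1/2}.$$
Next take $\chi$ equal to $1$ on $D_t$ and supported in $\Omega_t$. By \eqref{cln}, the $\omega_t$-gradients of $\chi$ and $\chi\Phi$ are bounded in $L^1(X_t,\nu_t)$. Their maximal functions are therefore bounded on a compact set $A_t\subset A'_t$ with $\nu_t(A_t)\geq c/2$. Hence
$$c|\Phi(a)-\Phi(b)|\leq d_t(a,b)\leq C|\Phi(a)-\Phi(b)|+CL^{-1/2},\qquad a,b\in A_t.$$
Choose $p_t\in A_t$. By \eqref{haj}, the mean of $\chi$ on $B(p_t,r)$ is at least $1/2$ for some fixed $r>0$. So $\nu_t(B(p_t,r))\leq C$, and volume comparison gives $c\leq\nu_t(B(p_t,1))\leq C$. Up to a constant, any renormalized limit measure $\nu$ is thus a limit of $\nu_t$.

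Along a subsequence, $A_t$ converges to a compact set $A\subset W$, and $\Phi$ converges to a bi-Lipschitz embedding $A\to\R^{d+2k}$. The measures $\nu_t|_{A_t}$ converge to a nonzero measure $\nu_A\leq\nu$ whose push-forward has bounded density. One of the sets $A'$ in the definition of the rectifiable dimension $\ell$ has $\nu_A(A')>0$. Then $A\cap A'$ has Hausdorff dimension $\ell$, and its image in $\R^{d+2k}$ has positive measure. Hence $\ell=d+2k$. \qed

\section{Proof of Theorem \ref{main2}}

Now $k=0$, $d=n$ and $\tau=1$. Thus
\begin{equation}\label{basic}
\mu_t=L^{-n}V_t,\qquad\nu_t=L^n\omega_t^n=e^{\psi_t}\mu_t,\qquad-C_0\leq\psi_t\leq2n\log L+C_0.
\end{equation}
Apply the first computation of Lemma \ref{mass} to a resolution of $\Y$ which preserves the snc locus. It shows that the $\mu_t$-mass outside neighborhoods of the point strata is $O(L^{-1})$. Consequently $(f_t)_*\mu_t$ converges to a measure $\mu$ which is a multiple of Lebesgue measure on each $B_o$, and
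\begin{equation}\label{tight}
\limsup_{t\to0}\mu_t(X_t\setminus f_t^{-1}K)\leq\mu(B\setminus K)\quad\text{for compact }K\subset B.
\end{equation}

Near $o$, $\Pi^*\K$ is generated by $\Omega=c_o\bigwedge_{j=1}^nd\log z_j$, normalized by $\|\Omega\|(o)=1$. Over compact subsets of $B_o$, the potential $-\log\|\Omega\|^2$ of $\theta$ is $O(e^{-cL})$, with all its derivatives in $w$. This is negligible even after multiplication by $CL$, and we suppress it in local computations. So we regard $\theta$-psh functions as psh functions of $w$, periodic in $\vartheta$, and
\begin{equation}\label{cma}
\det(4\,\partial_{w_i}\partial_{\bar w_j}\psi_t)=\kappa e^{\psi_t}.
\end{equation}
The barrier $-2n\log(1-|x-x^0|^2/r_0^2)$ gives, as in \eqref{upper}, locally uniformly over $B$,
\begin{equation}\label{interior}
\limsup_{t\to0}\psi_t\leq C-2n\log\dist(x,\partial B).
\end{equation}

\subsection{Estimates for the potential}
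The first lemma is a form of Ko\l odziej's stability argument \cite{Kol2}.

\begin{lemma}\label{dom}
Let $w$ be $(1-L^{-1/2})\theta$-psh, and put $E=\{\psi_t<w\}$ and $\eta=\|e^{\psi_t}1_E\|_{L^2(\mu_t)}^{1/n}$. If $\eta\leq L^{1/4}$, then $\psi_t\geq w-C\eta$ on $X_t$.
\end{lemma}

\begin{proof}
We may replace $w$ by $\max(w,-C_0)$ and assume $\eta>0$. Let $u$ be given by Lemma \ref{sub} for $g=\eta^{-n}e^{\psi_t}1_E$. For a large constant $C_1$, the function $w'=w+C_1\eta u$ is $\theta$-psh, and $(\theta+dd^cw')^n\geq2\omega_t^n$ on $E\supset\{\psi_t<w'\}$. The comparison principle gives $\psi_t\geq w'$.
\end{proof}

Choose sections $\tau_i$ of $m\K$ generating the ideal of $\mathcal{P}$, scaled so that
$$\rho_t=L^{-1}\log\sum\|\tau_i\|^2\leq0.$$
This function is $\frac mL\theta$-psh. Over $B_p$ it converges in measure to $\rho(x)=-2v_x(\mathfrak{m}_p)$, and $\rho\leq-c\dist(x,\partial B)$.

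\begin{proposition}\label{two}
There is $C$ such that, for every $0<\delta<1/2$ and all $t$ small depending on $\delta$,
$$\psi_t\geq\tfrac14|\log\delta|-C\ \text{ on }\{\rho_t\geq-\delta\},\qquad\psi_t\leq C|\log\delta|\ \text{ on }\{\rho_t\leq-\delta\}.$$
\end{proposition}

\begin{proof}
Put $A=\frac12|\log\delta|$ and $w=A+(A+C_0)\rho_t/(2\delta)$. The set $\{\psi_t<w\}$ lies in $\{\rho_t>-2\delta\}$, which has $\mu_t$-measure at most $C\delta$ by \eqref{tight}. On this set $e^{\psi_t}\leq\delta^{-1/2}$. Lemma \ref{dom} gives $\psi_t\geq w-C$, and the lower bound follows.

For the upper bound we reduce to \eqref{interior} by the maximum principle. Fix $p\in\mathcal{P}$ and a small affine neighborhood $U$ of $p$ in the algebraic family. Put $\mathcal{R}=\OO(U)[1/t]$. Let $K_\delta$ be the union, over small $t\neq0$, of the parts of $\{\rho_t\leq-\delta\}$ near $p$. Consider finite sets $T$ of rational points of the simplices $B_S$ with $\Pi(S)=p$. Call $T$ \emph{sufficient} if every element of
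$$\mathcal{R}_T=\{f\in\mathcal{R}\,|\,v_x(f)\geq0\text{ for all }x\in T\}$$
is bounded on $K_\delta$.

We use the following remark twice. Let $D_1,\dots,D_j$ be effective Cartier divisors supported on $Y_0$, no two with a common component, and let $\mathfrak{a}=\sum\OO(-D_i)$. By (b), the zero set of $\mathfrak{a}$ is a union of strata of codimension $j$. The fibers of the normalized blow-up of $\mathfrak{a}$ have dimension less than $j$. So every divisor over this zero set dominates one of those strata, and is the monomial valuation which takes equal values on $D_1,\dots,D_j$.

\emph{Step 1. There is a sufficient set whose points have all barycentric coordinates at least $c\delta$.} Write $Y_0=E+E'$ with $E=\Pi^{-1}(p)_{\rm red}$. By the Nullstellensatz, $\|s_E\|^N\leq C|t|^\delta$ on $K_\delta$ for some $N$ independent of $\delta$. Also $\|s_{E'}\|\geq c|t|$. Let $a=\lceil N/\delta\rceil$, and take the normalized blow-up of $\OO(-maE)+\OO(-mE')$ over $U$. Then $K_\delta$ is relatively compact in the open set where the second summand generates this ideal. The components of $\{t=0\}$ meeting that open set are the components of $E$, and the valuations with weights $(\frac1{a+1},\frac a{a+1})$ along the components of $E\cap E'$. By normality they form a sufficient set.

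\emph{Step 2. We may assume in addition that $T\subset B_p$.} Let $x\in B_S$ be rational, where $\Pi(S)=p$, $\dim S>0$, and $I$ is the index set of $S$. Let $S_\gamma\subset S\cap E_{j(\gamma)}$ be the strata of codimension one in $S$. There is at least one, by (c). With respect to a polarization of $S$, put
$$n_\gamma=\deg S_\gamma>0,\qquad\bar n=\sum n_\gamma,\qquad e_i=\deg E_i|_S\quad(i\in I).$$
Since $Y_0$ is principal, $\sum e_i=-\bar n$. For rational $\epsilon$ equal to a small fixed multiple of $\min x_i$, define $x^\gamma\in B_{S_\gamma}$ by
$$x^\gamma_i=x_i+\epsilon e_i/\bar n\quad(i\in I),\qquad x^\gamma_{j(\gamma)}=\epsilon.$$
We claim that
\begin{equation}\label{sweep}
v_x(f)\geq\sum_\gamma\frac{n_\gamma}{\bar n}\,v_{x^\gamma}(f)\quad\text{for }0\neq f\in\mathcal{R}.
\end{equation}
Granting this, we may replace $x$ by the points $x^\gamma$. After at most $n$ rounds, $T\subset B_p$ and the coordinates are still at least $c\delta$.

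To prove \eqref{sweep}, multiply $f$ by a power of $t$ to make it regular, and expand it in the equations of the $E_i$, $i\in I$, at a general point of $S$. Choose an exponent $\alpha$ of this expansion which minimizes $\alpha\cdot x$ and is the only minimizer of $\alpha\cdot x'$ for some rational $x'$ near $x$. The $m$-th power of its coefficient is a nonzero rational section $g$ of $\OO(-m\sum\alpha_iE_i)|_S$.

By the remark, $v_{x'}$ is the only Rees valuation near $S$ of $\sum\OO(-(m/x_i')E_i)$. Hence
$$|f|\leq C\max_i\|s_{E_i}\|^{\alpha\cdot x'/x_i'}$$
near $S$. Approaching general points of $S$ along $\|s_{E_i}\|=s^{x'_i}$, $s\to0$, we see that $g$ is locally bounded. Since $S$ is normal, $g$ is regular. If $m\beta_\gamma$ is its order along $S_\gamma$, then taking degrees gives
$$\sum n_\gamma\beta_\gamma+\alpha\cdot e\leq0.$$
The exponent $(\alpha,\beta_\gamma)$ occurs in the expansion of $f$ along $S_\gamma$. So $v_{x^\gamma}(f)\leq\alpha\cdot x+\epsilon(\beta_\gamma+\alpha\cdot e/\bar n)$, and averaging proves \eqref{sweep}.

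\emph{Step 3. The maximum principle.} Extract $T$ as in (a). The ring $\mathcal{R}_T$ is a quotient of the section ring of the strict transform of $X_0$, so it is finitely generated. The normal variety $\mathcal{Z}={\rm Spec}\,\mathcal{R}_T$ agrees with $U$ where $t\neq0$, and $K_\delta$ is relatively compact in it. The Krull domain $\mathcal{R}_T$ is cut out of $\mathcal{R}$ by the valuations in $T$. Hence each component of $Z_0=\{t=0\}\subset\mathcal{Z}$ is one of the $v_x$, $x\in T$.

At the generic point of the component given by $x\in B_o$, the map to $\Y$ is regular with value $o$, and the functions $z_j^m/t^{mx_j}$ are units. So there is a nowhere dense algebraic subset $\Sigma\subset Z_0$ with the following property. If $q_t\in X_t$ converges in $\mathcal{Z}$ to a point of $Z_0\setminus\Sigma$, then $f_t(q_t)$ converges to a point of $T$, and therefore $\limsup\psi_t(q_t)\leq C|\log\delta|$ by \eqref{interior}.

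Near any point of $Z_0$, choose a finite map $(t,\xi)$ onto a neighborhood of $0\in\C\times\C^n$. After a linear change of $\xi$, a small circle around $0$ in the $\xi_1$-axis misses the image of $\Sigma$. Take the preimages of the nearby parallel discs. They show that each nearby point of $X_t$ lies on a compact analytic curve in $X_t$ whose boundary is in a fixed compact subset of $\mathcal{Z}\setminus\Sigma$. These curves tend to $p$ in $\X$. On them $\psi_t+h$ is subharmonic, where $h$ is a potential of $\theta$ with $h(p)=0$. The maximum principle and a finite covering give the upper bound.
\end{proof}

\subsection{Peak sections and regularity}
Let $u_t$ be $\theta$-psh functions, locally uniformly bounded over $B$, with $t$ in a sequence tending to $0$. A subsequence converges in $L^1_{\rm loc}$ in the coordinates $w$. The limit is independent of $\vartheta$, so it is a function $u$ on $B$, convex on each simplex. We write $u_t\to u$. By Hartogs' lemma, the convex functions
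$$u_t^*(x)=\max_{f_t^{-1}(x)}u_t$$
converge to $u$ locally uniformly. Call $x_0$ \emph{good} for $u$ if $u$ has a second order Taylor expansion at $x_0$ with positive definite Hessian.

Suppose that $\det(4\,\partial_{w_i}\partial_{\bar w_j}u_t)=\kappa e^{u_t-H}$ for a continuous function $H$ on $B$. For each constant positive symmetric matrix $A$ of determinant one, the arithmetic-geometric mean inequality passes to the limit and gives $\tr(AD^2u)\geq n(\kappa e^{u-H})^{1/n}$ as measures. By Alexandrov's theorem,
\begin{equation}\label{subsol}
\det D^2u\geq\kappa e^{u-H}\quad\text{almost everywhere}.
\end{equation}
In particular, almost every point is then good.

\begin{lemma}\label{peak}
Let $u_t\to u$, where $u_t$ is $a_t\theta$-psh and $0<a_t\leq1$. Let $x_0$ be good for $u$. For small $\epsilon>0$, and $r>0$ small depending on $\epsilon$, there is $\lambda>0$ with the following property. Let $t$ be small, $N=\lambda L$, $|y-x_0|\leq r$, and let $l$ be an integer with $Na_t+2\leq l\leq N+3$. Then there is $\sigma\in H^0(X_t,l\K)$ such that
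$$\int_{X_t}\|\sigma\|^2e^{-Nu_t}d\mu_t\leq1,\qquad\frac1N\log\|\sigma\|^2\geq u(y)-C\epsilon^2r^2\ \text{ on }f_t^{-1}(y).$$
Here $C$ is independent of $\epsilon$ and $r$.
\end{lemma}

\begin{proof}
Let $Q$ be the Taylor polynomial of $u$ at $x_0$, and write $D_s=\{|x-x_0|\leq s\}$. For small $r$ and $t$, both $|u-Q|$ and $|u_t^*-Q|$ are at most $\epsilon^2r^2$ on $D_{6r}$. By convexity, the subgradients of $u_t^*$ on $D_{5r}$ are within $C\epsilon r$ of $\nabla Q$.

For $x\in D_{4r}$, let $\ell_x$ be the affine function with value $u_t^*(x)$ and slope $\nabla Q(x)$ at $x$. Put $\lambda=c_0/(\epsilon r)$. If $c_0$ is small, depending only on $Q$ and $n$, then $N|u^*_t-\ell_x|<1$ within distance $8\pi n/L$ of $x$. Take the ball of this radius in the coordinates $w$, centered at a maximum point of $u_t$ on $f_t^{-1}(x)$. There the psh function $N(u_t-\ell_x)$ is less than $1$ and vanishes at the center. By \cite[Theorem 4.4.5]{Ho}, for any such function $v$ the mean of $e^{-v}$ on the half ball is bounded by a dimensional constant. The half ball covers the preimage under $f_t$ of the ball of radius $1/L$ about $x$. Summing over a net of points $x$, we obtain
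\begin{equation}\label{skoda}
\int_{f_t^{-1}(D_{4r})}e^{-N(u_t-Q)}d\mu_t\leq Ce^{N\epsilon^2r^2}.
\end{equation}

For $a\in\mathbb{Z}^n$ and $b\in\C^*$, the function $\ell=N^{-1}\log|bz^a|^2$ is affine in $x$ with slope $-2a/\lambda$. These slopes form a lattice of mesh $2\epsilon r/c_0$. So we can make $\ell$ tangent to $Q$ at a point within $C\epsilon r$ of $y$. Then
$$\ell\leq Q,\qquad\ell(y)\geq Q(y)-C\epsilon^2r^2,\qquad\ell\leq Q-c_1r^2\ \text{ outside }D_{3r},$$
where $c_1$ depends only on $Q$. Let $\chi(x)$ be a cutoff function equal to $1$ on $D_{3r}$ and supported in $D_{4r}$. Put $\sigma_0=\chi\,bz^a\Omega^l$.

To solve the $\bar\partial$-equation we need some strict positivity. Choose sections $\gamma_i$ of $m\K$ generating the ideal of common denominators of the rational functions $z_1,\dots,z_n$ on $\X$, and put
$$\varsigma=L^{-1}\log\sum\|\gamma_i\|^2+\log\Big(1+\sum_{j=1}^n|z_j|^{2/L}\Big).$$
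The sections $z_j\gamma_i$ are holomorphic, so $\varsigma$ is $\frac mL\theta$-psh and bounded above. Near $o$ the common zeros of the $\gamma_i$ lie in $Y_0$, so $\varsigma$ is bounded below there. Its second term is $\log(1+\sum e^{-2x_j})$, so $\frac mL\theta+dd^c\varsigma\geq c\,dd^c|w|^2$ over $D_{4r}$.

The weight $Nu_t+\varsigma$ on $(l-1)\K$ has curvature at least $\theta+dd^c\varsigma$. The H\"ormander--Demailly estimate for $(n,1)$-forms \cite{De} and \eqref{skoda} give $\xi$ with $\bar\partial\xi=\bar\partial\sigma_0$ and
$$\int\|\xi\|^2e^{-Nu_t}d\mu_t\leq Cr^{-2}e^{-N(c_1-\epsilon^2)r^2}.$$
Over $D_{3r}$, $\xi$ is holomorphic. The mean value inequality on balls of radius $1/L$ gives
$$\|\xi\|^2\leq e^{N(Q(y)-(c_1-3\epsilon^2)r^2)}\quad\text{on }f_t^{-1}(y).$$
For small $\epsilon$ this is exponentially smaller than $e^{N\ell(y)}$. By \eqref{skoda}, the section $\sigma=e^{-N\epsilon^2r^2}(\sigma_0-\xi)$ has the required properties.
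\end{proof}

We use Savin's small perturbation theorem \cite{Sa}, combined with Schauder estimates, in the following form (cf.\ \cite{Li1}). Let $v$ be a smooth psh solution of \eqref{cma} near a point of $\C^n$. There are $\epsilon_0,r_0>0$ such that, for $r<r_0$, the smooth psh solutions which are within $\epsilon_0r^2$ of $v$ on the ball of radius $r$ form a bounded set in $C^\infty$ on the half ball.

\begin{proposition}\label{reg}
Suppose that $\psi_t\to\phi$ along a sequence. The set $R$ of good points of $\phi$ is open and has full measure. Over $R$ the convergence is smooth in the coordinates $w$, and $\phi$ solves \eqref{rma}.
\end{proposition}

\begin{proof}
By \eqref{subsol}, $R$ has full measure. Let $x_0\in R$, and apply Lemma \ref{peak} with $u_t=\psi_t$ and $a_t=1$. The function $w_0=N^{-1}\log\|\sigma\|^2-\epsilon^2r^2$ exceeds $\psi_t$ only on a set of $\mu_t$-measure at most $e^{-N\epsilon^2r^2}$. Since $\psi_t\geq-C_0$, the same holds for
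$$w=(1-2L^{-1/2})w_0-\epsilon^2r^2,$$
which is $(1-L^{-1/2})\theta$-psh. By \eqref{basic}, $e^{\psi_t}\leq CL^{2n}$. So Lemma \ref{dom} gives $\psi_t\geq w-o(1)$ everywhere, and in particular on $f_t^{-1}(y)$. Together with the convergence of $\psi_t^*$, this shows that for small $t$
\begin{equation}\label{flat}
|\psi_t-Q|\leq C\epsilon^2r^2\quad\text{on }f_t^{-1}(D_r).
\end{equation}

By \eqref{flat}, after adding constants, the functions $Q\pm3C\epsilon^2|w-x_0|^2$ touch $\psi_t$ from above and from below at interior points of the ball $|w-x_0|\leq r$. Using \eqref{cma} and letting $\epsilon,r\to0$, we get $\det D^2Q=\kappa e^{\phi(x_0)}$.

Choose affine coordinates $\xi$ centered at $x_0$ in which $Q$ has Hessian the identity. Solve $v_j''=e^{v_j}$ with $v_j(0)=0$ and $v_j'(0)=\partial_{\xi_j}Q(0)$. Then $v=\phi(x_0)+\sum v_j(\xi_j)$ solves \eqref{rma}, and $v=Q+O(|x-x_0|^3)$. For small $\epsilon$ and $r$, \eqref{flat} lets us apply Savin's theorem to $v$ and $\psi_t$. So the convergence is smooth over a neighborhood of $x_0$, and this neighborhood lies in $R$.
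\end{proof}

\subsection{Uniqueness}
To compare two sequences, we transfer potentials from one to the other through sections defined for all $t$. Call a function on $B$ \emph{algebraic} if it is a finite maximum of functions $b-\frac2\lambda v_x(\sigma)$. Here $b\in\R$, $\lambda>0$, and $\sigma$ is a section of a multiple of $\K$ over a punctured disc, meromorphic at $t=0$. The corresponding maximum of the functions $b+\frac1{\lambda L}\log\|\sigma\|^2$ is $\theta$-psh and uniformly bounded above, and it converges to the algebraic function along \emph{every} sequence $t\to0$.

\begin{lemma}\label{transfer}
Let $u_t$ be uniformly bounded and $\frac AL\theta$-psh for a constant $A$, with $u_t\to u$ along a sequence. Let $y$ be good for $u$ and let $\epsilon>0$. There is an algebraic function $\ell$ with $\ell\leq u+\epsilon$ on $B$ and $\ell(y)\geq u(y)-\epsilon$.
\end{lemma}

\begin{proof}
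Lemma \ref{peak} gives $\lambda$, and sections $\sigma_t$ of $l\K$ with $l$ a multiple of the index of $\K$ independent of $t$, such that $\frac1{\lambda L}\log\|\sigma_t\|^2\geq u(y)-\epsilon$ on $f_t^{-1}(y)$. By the integral bound and the mean value inequality,
$$\max_{f_t^{-1}(x)}\|\sigma_t\|\leq|t|^{c(x)-o(1)}\quad\text{for all }x\in B,\qquad c(x)=-\lambda u(x)/2.$$

Let $H$ be the free $\C\{t\}$-module of sections of $l\K$ near $X_0$, and let $D$ be its rank. A basis of $H$ restricts to a basis of $H^0(X_t,l\K)$ for small $t\neq0$. For an index $\iota=(o,a)$ with $a\in\mathbb{Z}^n$, let $\Lambda_\iota:H\to\C\{t\}$ be the coefficient of $z^a$ in the Laurent expansion of $\sigma/\Omega^l$ on the fibers near $o$. Then
$$v_x(\sigma)=\min_a\big(\ord_t\Lambda_{o,a}(\sigma)+a\cdot x\big),\qquad x\in B_o.$$
Cauchy's estimates give
$$|\Lambda_\iota(\sigma_t)|\leq|t|^{c_\iota-o(1)},\qquad c_\iota=\sup_{x\in B_o}\big(c(x)-a\cdot x\big).$$

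For $\sigma\in H$ we have $v_x(\sigma)\geq0$, so $\ord_t\Lambda_\iota(\sigma)-c_\iota\geq-\sup c$. The $\Lambda_\iota$ have no common kernel. Hence the quantity
$$\ord_t\det(\Lambda_{\iota_1},\dots,\Lambda_{\iota_D})-\sum_i c_{\iota_i}$$
has a finite infimum. Choose $\iota_1,\dots,\iota_D$ attaining it up to $\lambda\epsilon/2$, and let $\sigma^1,\dots,\sigma^D\in H[1/t]$ be the dual basis. By Cramer's rule, $\ord_t\Lambda_\iota(\sigma^i)\geq c_\iota-c_{\iota_i}-\lambda\epsilon/2$ for every $\iota$. Therefore
$$\ell(x)=-\frac2\lambda\min_i\big(c_{\iota_i}+v_x(\sigma^i)\big)\leq u(x)+\epsilon.$$
Finally $\sigma_t=\sum\Lambda_{\iota_i}(\sigma_t)\,\sigma^i|_{X_t}$. Evaluating on $f_t^{-1}(y)$ gives $\ell(y)\geq u(y)-\epsilon$.
\end{proof}

We regard $F\in C_c^\infty(B)$ as a function on $X_t$ through $f_t$, and put $h^F_t=(1-\Box)^{-1}F$.

\begin{proposition}\label{unique}
The limit $\phi$ of $\psi_t$ does not depend on the sequence. For $F,G\in C_c^\infty(B)$, the limit $\lim_{t\to0}\int h_t^FG\,d\nu_t$ exists.
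\end{proposition}

\begin{proof}
We may assume $F,G\geq0$. We pass to subsequences freely.

\emph{Step 1. A perturbed equation.} For $0\leq s\leq1$, use \cite{Au,Yau} to solve
$$(\omega_t+dd^cv)^n=e^{v-sG}\omega_t^n.$$
By the maximum principle, $0\leq v\leq s\max G$. The arithmetic-geometric mean inequality gives $\Box v\geq n(e^{(v-sG)/n}-1)\geq v-sG$, so $v\leq sh_t^G$. Since $\int h_t^Gd\nu_t=\int G\,d\nu_t\leq C$, it follows that $\int v^2d\nu_t\leq Cs^2$. Also $\int(e^{v-sG}-1)d\nu_t=0$. Hence
\begin{equation}\label{lin}
\int|sh_t^G-v|\,d\nu_t=\int(sG-v)\,d\nu_t\leq C\int(v-sG)^2d\nu_t\leq Cs^2.
\end{equation}
Fix $s$. Suppose that $\psi_t+v\to\phi_s$ along a first sequence, and that $\psi_t\to\phi'$ along a second one. Let $R'$ be the set of good points of $\phi'$, and put $\nu'=e^{\phi'}\mu$.

\emph{Step 2. There are algebraic functions $u^j\to\phi_s$, locally uniformly on $B$, with $-C\leq u^j\leq C(|\phi'|+1)$.} Let $h$ be a potential of $\theta$ near $\mathcal{P}$ which vanishes on $\mathcal{P}$. By Proposition \ref{two}, the psh function $\psi_t+v+h$ lies strictly between $-C_1$ and $A=C_1|\log\delta|$ on $\{\rho_t\leq-\delta/2\}$. Put
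$$b=-C_1+2(A+C_1)(1+\rho_t/\delta).$$
Define $u_t=\max(\psi_t+v+h,b)$ on that set and $u_t=b$ elsewhere. These functions satisfy the hypotheses of Lemma \ref{transfer}. Their limit along the first sequence equals $\phi_s$ on $\{\rho<-\delta\}$, and is at most $C|\log\delta|$. By the two bounds of Proposition \ref{two}, this limit is at most $C(|\phi'|+1)$ on $B$, with $C$ independent of $\delta$.

Almost every point is good for $\phi_s$, by \eqref{subsol}. Apply Lemma \ref{transfer} at more and more points of a countable dense set of good points in $\{\rho<-\delta\}$. Take the maximum of the resulting functions and $-C_1$, and let $\epsilon,\delta\to0$. This gives the $u^j$, because locally bounded convex functions which converge on a dense set converge locally uniformly.

\emph{Step 3. Comparison along the second sequence.} Write $h_t=h_t^F$. We have $0\leq h_t\leq\max F$. By Proposition \ref{reg} and elliptic estimates, $h_t$ converges smoothly over $R'$ to a function $h'$ on $R'$. Since $\Box\psi_t\leq n$,
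$$\int h_t(\psi_t+C_0)\,d\nu_t\leq\int F(\psi_t+C_0+n)\,d\nu_t\leq C.$$
So the mass of $h_t\nu_t$ on $\{\psi_t>A\}$ is at most $C/A$, for any $A>0$. On $\{\psi_t\leq A\}$ we have $h_t\nu_t\leq Ce^A\mu_t$. By \eqref{tight}, all but an arbitrarily small part of the mass of $h_t\nu_t$ therefore lies over a compact subset of $R'$. By Fatou's lemma, $\int h'(|\phi'|+1)\,d\nu'<\infty$.

For fixed $j$, let $u^j_t\to u^j$ be the associated uniformly bounded $\theta$-psh functions. Integration by parts gives
$$\int(u^j_t-\psi_t)F\,d\nu_t+\int h_t\tr_{\omega_t}(\theta+dd^cu^j_t)\,d\nu_t=\int h_t(u^j_t-\psi_t+n)\,d\nu_t.$$
The second integrand is a nonnegative measure, so it only decreases if we insert a cutoff function $0\leq\chi\leq1$ in $C_c^\infty(R')$. On the right, $u^j_t-\psi_t+n$ is bounded above. Let $t\to0$, and then let $j\to\infty$ using Step 2 and dominated convergence. We obtain
$$\int(\phi_s-\phi')F\,d\nu'+\int\chi h'\tr\big((D^2\phi')^{-1}D^2\phi_s\big)\,d\nu'\leq\int h'(\phi_s-\phi'+n)\,d\nu',$$
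where $D^2\phi_s$ is a nonnegative matrix-valued measure. By \eqref{rma} and \eqref{subsol}, the absolutely continuous part of the trace is at least
$$ne^{(\phi_s-\phi'-sG)/n}\geq n+\phi_s-\phi'-sG.$$
Letting $\chi\uparrow1$, we conclude that
\begin{equation}\label{key}
\int(\phi_s-\phi')F\,d\nu'\leq s\int h'G\,d\nu'.
\end{equation}

For $s=0$ this says $\phi_0\leq\phi'$. By symmetry the two limits agree, and we call the common limit $\phi$. For $s>0$, the self-adjointness of $\Box$, \eqref{lin} and \eqref{key} give, along the first sequence,
$$\lim\int h_t^FG\,d\nu_t=\lim\int h_t^GF\,d\nu_t\leq\int\frac{\phi_s-\phi}{s}F\,d\nu'+Cs\leq\int h'G\,d\nu'+Cs.$$
The last integral is the limit of $\int h_t^FG\,d\nu_t$ along the second sequence. Let $s\to0$, and then exchange the two sequences.
\end{proof}

Propositions \ref{two}, \ref{reg} and \ref{unique} prove parts i) and ii) of Theorem \ref{main2}.

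\subsection{Gromov-Hausdorff convergence}

\begin{lemma}\label{balls}
For $A,r>0$ there are $\delta,c>0$ such that, for small $t$, the condition $\psi_t(q)\leq A$ implies
$$B(q,r)\subset\{\rho_t\leq-\delta\},\qquad\mu_t(B(q,1))\geq c.$$
\end{lemma}

\begin{proof}
If $v\geq0$ and $\Box v\leq a$ on $X_t$, the heat kernel lower bound of \cite{LY} shows that the mean of $v$ on $B(q,r)$ is at most $C_r(\inf_{B(q,r)}v+a)$. Apply this to $\psi_t+C_0$. It follows that $\psi_t$ is bounded on a set with half the volume of the ball. By Proposition \ref{two}, $\rho_t\leq-\delta_1$ on this set, for some $\delta_1>0$. Now take
$$v=-\rho_t+\tfrac mL(\psi_t+C_0)\geq0.$$
Then $\Box v\leq mn/L$, and $v+\rho_t\to0$ uniformly by \eqref{basic}. The mean of $v$ on the ball is at least $\delta_1/2$, and the first assertion follows.

For the second we use an auxiliary equation, as in \cite{GS}. Let $E=B(q,1)$. By the first assertion and Proposition \ref{two}, $\psi_t\leq C$ on $E$. Take $u$ from Lemma \ref{sub} with $g=\mu_t(E)^{-1/2}1_E$. The function $\tilde u=u-\frac mL\psi_t$ satisfies $|\tilde u|\leq C_1$, and
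$$\Box\tilde u\geq c\,\mu_t(E)^{-1/(2n)}-1\quad\text{on }E.$$
By Laplacian comparison, $\Box\, d_t(q,\cdot)^2\leq C$ on $E$. If $\mu_t(E)$ were too small, then $\tilde u-3C_1d_t(q,\cdot)^2$ would be subharmonic on $E$ and larger at $q$ than on $\partial E$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} iii)]
By (c), any two point strata over $p$ are joined by a path in the snc locus of the one-dimensional strata over $p$. This path can be displaced into $X_t$, staying within distance $O(|t|^c)$ of $\Pi^{-1}(p)$. So for $x'\in R_p$, the tori $f_t^{-1}(x)$ and $f_t^{-1}(x')$ are joined by a path on which $\rho_t\leq-c$, and hence $\psi_t\leq C$. The unit balls centered on this path have $\mu_t$-measure at least $c$, while $\mu_t(X_t)\leq C$. Therefore the two tori stay at bounded distance.

Let $(W,d_W,\nu)$ be a subsequential limit of $(X_t,d_t,\nu_t,p_t)$. By part i), after passing to a further subsequence, the tori $f_t^{-1}(x')$ converge to points $\iota(x')\in W$. Small balls around these tori stay in the region of smooth convergence. So $\iota:(R_p,g_\phi)\to W$ is a locally isometric open embedding, and it identifies $e^\phi\mu$ with $\nu$.

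By Lemma \ref{balls} and Proposition \ref{two}, each ball $B(p_t,r)$ shrinks to $p$ in $\X$, and $\nu_t\leq C_r\mu_t$ on it. Since $R$ has full measure, \eqref{tight} gives $\nu(W\setminus\iota(R_p))=0$. As $\nu$ has full support, $\iota(R_p)$ is dense.

Let $W'$ be another subsequential limit. Both $L^2(W)$ and $L^2(W')$ are identified with $L^2(R_p,e^\phi\mu)$. Under a lower Ricci bound, pointed measured Gromov-Hausdorff convergence implies Mosco convergence of the Dirichlet energies, and hence convergence of the resolvents \cite{GMS}. By Proposition \ref{unique}, $W$ and $W'$ have the same resolvent. They therefore have the same Sobolev space $W^{1,2}$.

For $a\in R_p$ and $r>0$, the function $\max(r-d_W(a,\cdot),0)$ thus belongs to $W^{1,2}(W')$. Its gradient can be computed on $R_p$, where it is at most $1$. On a Ricci limit space, such a function has a $1$-Lipschitz representative \cite{AGS}. Hence $d_W\leq d_{W'}$ on $R_p$, and by symmetry equality holds. So the identity of $R_p$ extends to a measure-preserving pointed isometry $W\to W'$, and the whole family converges.
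\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
The toric valuations are lc places, so $p\in\mathcal{P}$. The toric chart gives a fibration $f_t$ over compact subsets of $B_\sigma$, and \eqref{cma} holds there. Place the origin inside $B_\sigma$, and let $\phi_\sigma$ be the Cheng--Yau solution. Then
$$\phi^\lambda(x)=\phi_\sigma(x/\lambda)-2n\log\lambda$$
solves \eqref{rma} on $\lambda B_\sigma$. For $\lambda<1$, the maximum principle gives $\psi_t\leq\phi^\lambda+o(1)$.

For $\lambda>1$, $\phi^\lambda$ is bounded on $B_\sigma$. The ideal $\mathfrak{m}_p$ is monomial, so $\rho_t$ converges locally uniformly to $-2v_x(\mathfrak{m}_p)$, which vanishes on $\partial B_\sigma$. By Proposition \ref{two}, $\psi_t\geq\phi^\lambda$ over the boundary of a sufficiently large compact subset of $B_\sigma$. The maximum principle gives $\psi_t\geq\phi^\lambda-o(1)$ over this subset.

Letting $\lambda\to1$, we see that $\psi_t\to\phi_\sigma$ locally uniformly. By Savin's theorem the convergence is smooth. Since $g_{\phi_\sigma}$ is complete, $(B_\sigma,g_{\phi_\sigma})$ is the whole pointed limit.
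\end{proof}

\end{document}
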